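\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Periodic orbits for polygonal billiards of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem 6}
\newtheorem*{thmB}{Theorem 7}

\begin{document}

\maketitle
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

\begin{abstract}
We prove that if the angles of a polygon span a one-dimensional space over $\mathbb Q$ modulo $\pi\mathbb Q$, then the billiard is recurrent in every direction and almost every orbit perpendicular to a side is periodic. This covers every triangle with a rational angle or with rationally dependent angles. Among the triangles in which two angles have a given rational ratio, all but countably many have infinitely many periodic families.
\end{abstract}

\section{Overview}

A periodic orbit of a polygonal billiard is surrounded by parallel periodic orbits. A maximal band of them is called a \textit{periodic family}. Its edges consist of generalized diagonals, the orbits running from a vertex to a vertex. In rational polygons both objects are plentiful [10], [11].

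\begin{thm}[Masur, 1988, 1990]
If all angles lie in $\pi\mathbb Q$, then for large $n$ the number of generalized diagonals and the number of periodic families of length at most $n$ lie between $C_1n^2$ and $C_2n^2$, where $C_1>0$.
\end{thm}

Katok's list of resistant problems [9] asks what survives for other polygons:

\textit{Does every polygon have a periodic orbit, and how fast do the numbers of periodic orbits and generalized diagonals grow?}

Right triangles have been the main testing ground [1], [14].

\begin{thm}[Cipra, Hanson, Kolan, 1995]
In a right triangle, almost every orbit perpendicular to a side is periodic.
\end{thm}

\begin{thm}[Scheglov, 2022]
For almost every right triangle and every $\epsilon>0$, the number $P_n$ of generalized diagonals with at most $n$ reflections satisfies $\limsup P_n/n^{2/\sqrt3-\epsilon}>0$.
\end{thm}

Both theorems rest on the same feature. The directions taken by an orbit are indexed by an integer, and the orbit can change this integer only at the hypotenuse. For some values of the index the hypotenuse is almost parallel to the flow. It then forms a narrow \textit{gate}, which traps most of a beam and so produces periodic orbits. Gutkin and Troubetzkoy [6] extended Theorem 2 to other polygons with gates, such as parallelograms. In a triangle with an angle $2\pi/3$, however, the index changes through several copies of a side. These are never all nearly parallel to the flow, and no gate is visible.

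Let $G\subset\mathbb R/2\pi\mathbb Z$ be the group generated by the doubled angles of a polygon. The \textit{rank} of the polygon is the rank of $G$, so rational polygons have rank zero. A triangle with angles $A,B$ has rank at most one exactly when $pA+qB\in\pi\mathbb Q$ for some integers $p,q$, not both zero. Such triangles fill a dense union of lines in the parameter plane. The two results closest to ours are [17] and [13].

\begin{thm}[Troubetzkoy, 2004]
In an ergodic polygon of rank one, almost every orbit returns parallel to itself.
\end{thm}

\begin{thm}[OpenAI, 2026]
The billiard flow in a triangle with an angle outside $\pi\mathbb Q$ is ergodic.
\end{thm}

Here we show that in rank one the dynamics supplies a gate even when the geometry does not. Informally, a beam of positive width running through all values of the index would take equidistributed directions. Its average would be an absolutely continuous invariant measure with nonzero drift, which ergodicity forbids. The idea of setting ergodicity against an integer cocycle of zero mean is Troubetzkoy's, and he also applied it to periodic orbits. We give a form of it that is uniform over all directions, including the perpendicular ones. We then show that for generic parameters the periodic families obtained cannot be finite in number. Our results are the following.

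\begin{thm}
Let $P$ be any polygon of rank one.

1) For every side and every direction pointing from it into $P$, almost every orbit leaving the side in that direction leaves it again in the same direction infinitely often, arbitrarily close to its starting point.

2) For every side, almost every orbit perpendicular to it is periodic.
\end{thm}

Here ``almost every'' refers to length on the side. No Diophantine or genericity condition is imposed. In particular, part 2 holds in every triangle with a rational angle, however obtuse.

\begin{thm}
Suppose that the angles of $P$ are congruent modulo $\pi$ to integer multiples of a number $\alpha$ with $e^{i\alpha}$ transcendental. If $P$ is a triangle, it has infinitely many periodic families perpendicular to sides. For any number of sides, the same holds for almost every choice of side lengths.
\end{thm}

Thus for any positive integers $p,q$, all but countably many triangles with two angles $p\alpha$, $q\alpha$ have infinitely many periodic families.

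Explicit periodic orbits on segments of some of these lines are given in [5], [7]. Computer-assisted proofs give a periodic orbit in triangles with angles up to $100^\circ$ [15] and $112.3^\circ$ [16]. Hooper [8] found open sets of polygons with infinitely many families. A recent preprint of Forni [3] states that every polygon has at least one periodic orbit. We do not use it, and the conclusions of Theorems 6 and 7 do not follow from that statement.

These results fall short of Katok's full question. They give no new estimate on $P_n$ and no growth rate for periodic families. They also say nothing about triangles of rank two, which have full measure.

\section{Development along the trajectory and the flat sphere}

A polygon $P\subset\mathbb C$ is bounded and simple, has no angle equal to $\pi$, and need not be convex. Its sides, oriented counterclockwise, are the vectors
\[
v_j=\ell_je^{i\phi_j},\qquad \sum_j v_j=0 .
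\]
Any side may be taken as the first, and we rotate $P$ so that $\phi_1=0$. Then $G$ is generated by the numbers $2\phi_j$.

Glue $P$ to its complex conjugate $\overline P$ along corresponding sides. This gives a flat sphere $S$ with cone points at the vertices. Under the folding map $S\to P$, geodesics become billiard orbits. We measure the angle $\psi$ of a geodesic in the plane of the face which it currently occupies. On crossing the side $j$,
\begin{equation}\label{turn}
\psi\mapsto\psi-2\phi_j\quad\text{from $P$ to $\overline P$},\qquad
\psi\mapsto\psi+2\phi_j\quad\text{from $\overline P$ to $P$}.
\end{equation}

Let $\Omega$ be the set of unit vectors based at interior points of the sides and transversal to them. We record such a vector by the face it enters, its base point and its angle $\psi$ in that face. Then $\Omega$ is the interior of a finite disjoint union of closed rectangles (side $\times$ half-circle). Weak convergence of measures will refer to this compact space.

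On the vectors of angle $\psi$, let $\lambda_\psi$ be the measure given by the width of a parallel beam. It is length along the side, multiplied by the sine of the angle between the vector and the side. It depends weakly continuously on $\psi$. Put $\mu=\int\lambda_\psi\,d\psi$.

The first return map $F$ of the geodesic flow to $\Omega$ is invertible, preserves $\mu$, and is continuous outside a $\mu$-null set. It takes parallel beams to parallel beams of the same width. In each direction only countably many vectors have orbits that hit a vertex, and we discard them.

\begin{Lemma}\label{perp}
A billiard orbit which meets the boundary perpendicularly at two different times is periodic.
\end{Lemma}

\begin{proof}
At each of the two hits the orbit reverses its velocity. So it runs back and forth along the part between them.
\end{proof}

\section{Invariant functions on the flat sphere}

We need ergodicity on the double $S$ of an arbitrary irrational polygon, and we include a short proof. It is built on the identity for the raising and lowering operators used by Forni and Moll [4] for regular invariant functions, and in [13] for triangles.

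Let $M$ be the unit tangent bundle of $S$ with the vertices removed. It carries the Liouville measure $m=dx\,d\psi$, and $\|\cdot\|$ denotes the norm of $L^2(m)$. In a flat chart put
\[
X=\cos\psi\,\partial_1+\sin\psi\,\partial_2,\qquad Y=-\sin\psi\,\partial_1+\cos\psi\,\partial_2 .
\]
These fields do not depend on the chart, and they commute. They generate measure preserving flows $X^s$, $Y^s$, defined outside null sets, and $X^s$ is the geodesic flow.

Write $w=\sum_n w_n$, where $w_n$ depends on $\psi$ as $e^{in\psi}$. The operators
\[
\eta_\pm=\tfrac12(X\mp iY)=\tfrac12e^{\pm i\psi}(\partial_1\mp i\partial_2)
\]
change the index $n$ by $\pm1$. Derivatives are understood in the sense of distributions.

\begin{Lemma}\label{energy}
Suppose that $w$, $Xw$, $Yw$ belong to $L^2(m)$ and that $w$ vanishes over a neighbourhood of the vertices. Then for every $n$
\[
\|\eta_+w_n\|^2=\|\eta_-w_n\|^2\le\|Xw\|\,\|Yw\| .
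\]
\end{Lemma}

\begin{proof}
In a chart, $w_n=f(x)e^{in\psi}$ with $f\in H^1$. A partition of unity and mollification approximate $w_n$, together with $Xw_n$ and $Yw_n$, by smooth compactly supported functions. For such functions, integration by parts and $[X,Y]=0$ show that the $\eta_+$ and $\eta_-$ derivatives have equal norms. This proves the equality.

Call the common value $a_n$. Since $\sum a_n=\|\eta_+w\|^2$ is finite, $a_n\to0$. Put $p=\eta_+w_{j-1}$ and $q=\eta_-w_{j+1}$. Then $(Xw)_j=p+q$ and $(Yw)_j=i(p-q)$, so
\[
a_{j-1}-a_{j+1}=\operatorname{Re}\langle p+q,p-q\rangle\le\|(Xw)_j\|\,\|(Yw)_j\| .
\]
Sum over $j=n+1,n+3,\dots$ and apply the Cauchy--Schwarz inequality.
\end{proof}

Fix $T\ge1$ and consider the ellipses
\[
E(r)=\{(a,b):a^2/T^2+T^2b^2<r^2\},
\]
which have area $\pi r^2$. For $z\in M$, look at the straight segments issued from the base point of $z$ with displacement $aX+bY$. Let $\rho(z)$ be the largest $r$ such that none of them with $(a,b)\in E(r)$ ends at a vertex. These segments develop $E(\rho(z))$ into $S$ by a local isometry. Let $\Theta$ be the sum of the cone angles of $S$.

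\begin{Lemma}\label{rho}
The function $\rho$ is locally Lipschitz and is at most $T$ times the distance to the vertices. Moreover
\[
|X\rho|\le 1/T,\qquad |Y\rho|\le T,\qquad m\{\rho<r\}\le\pi\Theta r^2 .
\]
\end{Lemma}

\begin{proof}
Move $z$ by parallel translation to a point of the developed ellipse lying on $\partial E(d)$. The ellipse $E(\rho(z)-d)$ still develops around the new point. This gives the bounds on $X\rho$ and $Y\rho$. A rotation of $z$ by a small angle $\theta$ changes $\rho$ by a factor $1+O_T(\theta)$, so $\rho$ is locally Lipschitz. The segment to a nearest vertex gives the bound by the distance.

If $\rho(z)<r$, a segment with displacement in $E(r)$ joins the base point of $z$ to a vertex. Describe $z$ by the direction $\omega$ of this segment at the vertex, its length $l$, and the angle $\varphi$ it makes with $z$. In these coordinates $m$ is $l\,dl\,d\varphi\,d\omega$. The variable $\omega$ has total range $\Theta$, and $(l,\varphi)$ are polar coordinates on $E(r)$. The last bound follows.
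\end{proof}

\begin{Lemma}\label{erg}
If $G$ is infinite, the geodesic flow on $M$ is ergodic. Hence $F$ is ergodic for $\mu$.
\end{Lemma}

\begin{proof}
Let $u$ be the indicator function of an invariant set. We approximate $u$ by functions for which the right side in Lemma \ref{energy} is small.

Fix $0<\delta<1/2$ and put $L=\log(1/\delta)$. Define a cutoff by
\[
\chi=0\ \text{ if }\rho\le\delta^2,\qquad
\chi=\frac{\log(\rho/\delta^2)}{L}\ \text{ if }\delta^2\le\rho\le\delta,\qquad
\chi=1\ \text{ if }\rho\ge\delta .
\]
It vanishes over a neighbourhood of the vertices. By Lemma \ref{rho}, each dyadic range of $\rho$ contributes at most $4\pi\Theta$ to $\int\rho^{-2}dm$. Therefore
\begin{equation}\label{cut}
\|X\chi\|\le\frac{C}{T\sqrt L},\qquad \|Y\chi\|\le\frac{CT}{\sqrt L},
\end{equation}
where $C$ depends only on $P$.

Choose a smooth probability density $\beta$ supported in $|b|<\delta^2/2$, and put
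\[
\tilde u=\int\beta(b)\,u\circ Y^{b/T}\,db .
\]
Then $0\le\tilde u\le1$. Since $\int\beta'=0$,
\[
\|Y\tilde u\|\le T\,\|\beta'\|_{L^1}\sup_{|b|\le\delta^2}\|u\circ Y^{b/T}-u\| .
\]
The flow $Y^s$ acts strongly continuously on $L^2(m)$. So as $T\to\infty$ we have $\|Y\tilde u\|=o(T)$ and $\|\tilde u-u\|\to0$.

Suppose $\rho(z)>\delta^2/2$, $|b|\le\delta^2/2$ and $s$ is small. Then $X^sY^{b/T}z=Y^{b/T}X^sz$, because both paths lie in the developed ellipse. As $u$ is invariant, $X\tilde u=0$ on the open set $\{\rho>\delta^2/2\}$, which contains the support of $\chi$.

For $w=\chi\tilde u$ we thus have $Xw=\tilde u\,X\chi$ and $Yw=\tilde u\,Y\chi+\chi\,Y\tilde u$. By \eqref{cut} and Lemma \ref{rho},
\[
\limsup_{T\to\infty}\|Xw\|\,\|Yw\|\le\frac{C^2}{L},\qquad
\limsup_{T\to\infty}\|w-u\|\le\sqrt{\pi\Theta}\,\delta .
\]
Letting $\delta\to0$, we obtain a sequence $w\to u$ in $L^2(m)$ along which $\|Xw\|\,\|Yw\|\to0$. Lemma \ref{energy} gives $\eta_\pm u_n=0$ for every $n$.

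Hence $u_n=c\,e^{in\psi}$ in each connected chart, with $c$ constant. Let $c_+$ and $c_-$ be the constants on the two faces. By \eqref{turn}, $c_+=c_-e^{-2in\phi_j}$ for all $j$, and $\phi_1=0$ gives $c_+=c_-$. If this constant is nonzero, then $ng=0$ for all $g\in G$. Since $G$ is infinite, this forces $n=0$. So $u$ is constant.
\end{proof}

\section{Polygon development map}

In this section $P$ has rank one. Choose a surjective homomorphism $h:G\to\mathbb Z$. Its kernel is finite.

For a direction $\psi_0$, let $\Omega(\psi_0)$ be the set of vectors of $\Omega$ with angle in $\psi_0+G$. By \eqref{turn} it is invariant under $F$. The restriction of $F$ to $\Omega(\psi_0)$ is the \textit{polygon development map}, the analogue of the rhombus development map of [14]. It preserves the infinite measure
\[
\lambda=\sum_{g\in G}\lambda_{\psi_0+g}.
\]
The \textit{level} of a vector of angle $\psi$ is the integer $k=h(\psi-\psi_0)$. Each level has measure bounded by a constant depending only on $P$.

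One step of $F$ changes the level by $\kappa(z)=h(\psi(Fz)-\psi(z))$. This function is defined on almost all of $\Omega$ and is continuous outside a $\mu$-null set. It is bounded by $N=\max_j|h(2\phi_j)|$.

\begin{Lemma}\label{mean}
1) $\int\kappa\,d\mu=0$.

2) As $R\to\infty$, the measures $\frac1R\lambda|_{\{1\le k\le R\}}$ converge weakly to a constant multiple of $\mu$, uniformly in $\psi_0$.
\end{Lemma}

\begin{proof}
By \eqref{turn}, $\kappa(z)=-h(2\phi_j)$ if $Fz$ enters $\overline P$ through the side $j$, and $\kappa(z)=h(2\phi_j)$ if it enters $P$ through that side. Both sets of vectors $z$ have $\mu$-measure $2\ell_j$. This proves part 1.

Choose $g_1\in G$ with $h(g_1)=1$. It is an irrational rotation, and the angles at level $k$ are $\psi_0+kg_1+\ker h$. For continuous $f$, the function $\psi\mapsto\int f\,d\lambda_\psi$ is continuous. Part 2 therefore follows from the unique ergodicity of the rotation by $g_1$.
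\end{proof}

Let $W(\psi_0,R)$ be the set of vectors which cross the first $R$ levels without falling back. That is, $z\in W(\psi_0,R)$ if $k(z)\le0$ and there is $\tau=\tau(z)\ge1$ with
\[
1\le k(F^iz)\le R\quad(0<i<\tau),\qquad k(F^\tau z)>R .
\]
The next lemma replaces the narrow gate.

\begin{Lemma}\label{gate}
As $R\to\infty$, $\ \sup_{\psi_0}\lambda(W(\psi_0,R))\to0$.
\end{Lemma}

\begin{proof}
Suppose not. Then there are $\epsilon>0$ and a sequence of pairs $(\psi_0,R)$ with $R\to\infty$ along which $W=W(\psi_0,R)$ has measure at least $\epsilon$. The set $W$ lies in the levels $-N<k\le0$, so $\lambda(W)$ is also bounded above. Put
\[
A=\{F^iz:\ z\in W,\ 0<i<\tau(z)\},\qquad \nu_R=\frac1R\,\lambda|_A .
\]
Each point of $A$ has only one representation $F^iz$, because $z$ is its last predecessor with level at most $0$. Summing the changes of level along each orbit segment gives
\begin{equation}\label{drift}
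\int\kappa\,d\nu_R=\frac1R\int_W\big(k(F^{\tau}z)-k(Fz)\big)\,d\lambda\ \ge\ \frac{R-N}{R}\,\epsilon .
\end{equation}
The sets $A$ and $F(A)$ differ only by the first and last points of these segments. So $F_*\nu_R-\nu_R$ has total variation at most $2\lambda(W)/R$, which tends to zero.

The set $A$ lies in the levels $1,\dots,R$. By Lemma \ref{mean}, a subsequence of $\nu_R$ converges weakly to a measure $\nu\le c\mu$. Thus $F$ and $\kappa$ are continuous $\nu$-almost everywhere, and we can pass to the limit:
\[
F_*\nu=\nu,\qquad \int\kappa\,d\nu\ge\epsilon .
\]
By Lemma \ref{erg}, the absolutely continuous invariant measure $\nu$ is a multiple of $\mu$. Then $\int\kappa\,d\nu=0$ by Lemma \ref{mean}, a contradiction.
\end{proof}

\begin{Lemma}\label{cons}
For every $\psi_0$ and every measurable $B\subset\Omega(\psi_0)$, $\lambda$-almost every point of $B$ returns to $B$ infinitely often.
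\end{Lemma}

\begin{proof}
Suppose that the level along the forward orbit of $z$ tends to $+\infty$. Count levels from the direction $\psi_1$ of $z$. The last point of the orbit with level at most $0$ lies in $\bigcap_RW(\psi_1,R)$, which is a null set by Lemma \ref{gate}. There are countably many choices of $\psi_1$ and of the time of this last visit. So such points $z$ form a null set. Replacing $h$ by $-h$ gives the same for $-\infty$. Since the steps are bounded, almost every orbit visits some level infinitely often.

Let $D$ be the set of points of $B$ which never return to $B$. The sets $F^iD$, $i\ge0$, are disjoint. So for each level $k_0$,
\[
\int_D\#\{i\ge0:k(F^iz)=k_0\}\,d\lambda\le\lambda\{k=k_0\}<\infty .
\]
Almost every point of $D$ therefore visits each level only finitely often. Hence $\lambda(D)=0$. A point of $B$ with finitely many returns lies in $\bigcup_{i\ge0}F^{-i}D$, which is also null.
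\end{proof}

\begin{thmA}
In a polygon of rank one every direction is recurrent, and almost every orbit perpendicular to a side is periodic.
\end{thmA}

\begin{proof}
Fix a side and a direction $\psi_0$ pointing from it into $P$. Let $B$ consist of the vectors of angle $\psi_0$ entering the face $P$ through a subinterval of this side. On $B$ the measure $\lambda$ is a positive multiple of length. Applying Lemma \ref{cons} to a countable base of subintervals proves part 1.

If $\psi_0$ is perpendicular to the side, an orbit returning to $B$ meets the side perpendicularly twice. By Lemma \ref{perp} it is periodic.
\end{proof}

\section{Mirror and cylinders}

We now take $P$ as in Theorem 7. Then $\phi_j\equiv n_j\alpha\pmod\pi$ with integers $n_j$ and $n_1=0$. Replacing $\alpha$ by a multiple, we may assume that the $n_j$ have greatest common divisor $1$. The polygon has rank one. Put $t=e^{-2i\alpha}$. This number is transcendental, and $\overline{v_j}=t^{n_j}v_j$.

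We develop all directions $\pi/2+2k\alpha$ at once. Take the \textit{tiles}
\[
P_k^+=-it^kP,\qquad P_k^-=-it^k\overline P\qquad(k\in\mathbb Z).
\]
These are the two faces, rotated so that the direction $\pi/2+2k\alpha$ points to the right. Let $e_{j,k}$ be the side $j$ of $P_k^+$. It is the vector $-it^kv_j$. Following \eqref{turn}, glue it by a translation to the side $j$ of $P^-_{k-n_j}$. Removing the corners of the tiles, we obtain a translation surface $\mathcal S$ of infinite area. Its horizontal flow has first return map $F$ on $\Omega(\pi/2)$. The tiles have boundaries
\begin{equation}\label{bdry}
\partial P_k^+=\sum_je_{j,k},\qquad \partial P_k^-=-\sum_je_{j,k+n_j}.
\end{equation}

Since $n_1=0$ and the $n_j$ are coprime, all tiles with indices $k$ and $k+1$ can be joined by chains of adjacent tiles whose indices stay within a fixed distance of $k$. In particular $\mathcal S$ is connected.

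The reflection $\zeta\mapsto-\overline\zeta$ takes $P_k^\pm$ to $P_{-k}^\mp$ and respects the gluing. It defines an isometric involution $\sigma$ of $\mathcal S$. This involution reverses the horizontal direction, preserves the vertical one, and takes $e_{j,k}$ to $e_{j,n_j-k}$. Its fixed set $Z$ is the union of the sides $e_{j,k}$ with $n_j=2k$. We call $Z$ the \textit{mirror}. It contains $e_{1,0}$.

The side $e_{j,k}$ is parallel to $ie^{i(n_j-2k)\alpha}$. So no side is horizontal, and the sides in $Z$ are vertical. A horizontal trajectory crossing $Z$ is therefore a perpendicular billiard orbit. It is symmetric under $\sigma$ about each crossing, so it is closed if it crosses $Z$ twice. By Lemma \ref{cons},
\begin{equation}\label{closed}
\text{almost every point of $Z$ lies on a closed horizontal trajectory.}
\end{equation}

A \textit{cylinder} is a connected component of the union of the closed horizontal trajectories. Its trajectories all cross the same sides in the same order, so it has finite area. Its upper and lower edges are finite chains of horizontal \textit{saddle connections}, that is, of segments joining two corners with no corner in between.

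Let $\mathcal L$ be the real vector space of all $(\ell_j)$ with $\sum\ell_je^{i\phi_j}=0$. We call the side lengths of $P$ \textit{generic} if every relation
\[
\sum_j\ell_je^{i\phi_j}Q_j(t)=0,\qquad Q_j\in\mathbb Z[x,x^{-1}],
\]
which they satisfy holds on all of $\mathcal L$. The other length vectors lie in countably many proper subspaces of $\mathcal L$. For a triangle $\dim\mathcal L=1$, so its side lengths are always generic.

The next lemma is a version of the principle that persistently equal saddle connections are homologous, familiar for compact surfaces from [2], [12].

\begin{Lemma}\label{hom}
Let the side lengths be generic. If two oriented saddle connections $\gamma,\gamma'$ in $\mathcal S$ are equal as plane vectors, they have the same algebraic intersection number with every closed curve in $\mathcal S$.
\end{Lemma}

\begin{proof}
Replace each passage of $\gamma$ or $\gamma'$ through a tile by an arc along the boundary of that tile. This changes neither the total vector nor the intersection numbers with closed curves. The chain $\gamma-\gamma'$ becomes a finite integer combination $c=\sum q_{j,k}e_{j,k}$.

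Put $Q_j(x)=\sum_kq_{j,k}x^k$. The total vector of $c$ is zero, so $\sum_j\ell_je^{i\phi_j}Q_j(t)=0$. By genericity this linear form vanishes on $\mathcal L$. It is therefore a complex combination of the two forms $\sum\ell_je^{i\phi_j}$ and $\sum\ell_je^{-i\phi_j}$. Thus there are complex numbers $a,b$ with
\[
Q_j(t)=a+b\,t^{n_j}\quad\text{for all }j .
\]
Choose $r$ with $n_r\ne0$ and eliminate $a$ and $b$. The resulting equalities
\[
(x^{n_r}-1)(Q_j-Q_1)=(x^{n_j}-1)(Q_r-Q_1)
\]
hold at $x=t$. Since $t$ is transcendental, they hold identically.

The polynomial $x^{n_r}-1$ is invertible in the ring $\mathbb Z((x))$ of formal Laurent series. In this ring put
\[
B=\frac{Q_r-Q_1}{x^{n_r}-1}=\sum B_kx^k,\qquad A=Q_1-B=\sum A_kx^k .
\]
Then $Q_j=A+Bx^{n_j}$ for all $j$. By \eqref{bdry} this says that
\[
c=\sum_kA_k\,\partial P_k^+-\sum_kB_k\,\partial P_k^- .
\]
A closed curve in $\mathcal S$ meets finitely many tiles and has intersection number zero with the boundary of each. So its intersection number with $c$ is zero.
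\end{proof}

\begin{Lemma}\label{edge}
Let the side lengths be generic, and let $C$ be a cylinder which meets $Z$. Then every saddle connection on an edge of $C$ crosses $Z$.
\end{Lemma}

\begin{proof}
All trajectories of $C$ cross $Z$, so $\sigma$ takes each of them to itself. It therefore preserves each edge of $C$.

Let $\gamma$ lie on the upper edge; the lower edge is treated in the same way. Then $\gamma'=\sigma\gamma$ also lies on the upper edge and has the same length. If $\gamma'=\gamma$, then $\sigma$ fixes the midpoint of $\gamma$, and this point lies in $Z$. Suppose that $\gamma'\ne\gamma$, so that the two are disjoint. Orient both to the right.

By Lemma \ref{hom}, we can count the signed crossings with $\gamma-\gamma'$ along any path starting in $C$, and the result depends only on the endpoint. This gives a locally constant function $f$ on $\mathcal S\setminus(\gamma\cup\gamma')$. It vanishes on $C$, increases by $1$ upwards across $\gamma$, and decreases by $1$ upwards across $\gamma'$. Since $C$ lies immediately below both,
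\[
f=0\ \text{ just below $\gamma$ and $\gamma'$},\qquad
f=1\ \text{ just above $\gamma$},\qquad
f=-1\ \text{ just above $\gamma'$}.
\]

Only finitely many tiles meet $\gamma\cup\gamma'$. The chains of adjacent tiles described above show that $f$ takes a single value on all tiles with $k$ large and positive, and a single value on all tiles with $k$ large and negative. So one of the three sets $\{f=1\}$, $\{f=-1\}$, $\{f=0\}$ lies in finitely many tiles.

That set is a finite union of polygons, cut from the tiles by $\gamma$ and $\gamma'$. Integrate the differential of the horizontal coordinate around all these polygons. The total is zero, and the contributions of the sides of the tiles cancel in pairs. What remains is $|\gamma|$, $|\gamma'|$ or $-|\gamma|-|\gamma'|$ in the three respective cases. None of these is zero, a contradiction.
\end{proof}

\begin{thmB}
Suppose that the angles of $P$ are congruent modulo $\pi$ to integer multiples of $\alpha$, that $e^{i\alpha}$ is transcendental, and that the side lengths are generic. Then $P$ has infinitely many periodic families perpendicular to sides.
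\end{thmB}

\begin{proof}
Suppose that only finitely many cylinders meet $Z$. Let $K$ be the union of their closures in $\mathcal S$. It is closed and has finite area. By \eqref{closed} it is nonempty and contains the trajectory of almost every point of $Z$.

We claim that $K$ is open. A point of $K$ lies either in one of the cylinders, where there is nothing to prove, or on a saddle connection $\gamma$ of an edge. By Lemma \ref{edge}, $\gamma$ crosses $Z$ at some point $z$. A short vertical interval $I\subset Z$ around $z$ extends to both sides of $\gamma$. Flowing $I$ along $\gamma$ covers a neighbourhood of the given point. Almost all of this neighbourhood lies in $K$, and $K$ is closed, so all of it does.

Since $\mathcal S$ is connected, $K=\mathcal S$. This is impossible because $\mathcal S$ has infinite area.

So infinitely many cylinders meet $Z$. The projection from $\mathcal S$ to the phase space of the billiard is at most two-to-one. It takes each of these cylinders onto a periodic family perpendicular to a side. The number of such families is therefore infinite.
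\end{proof}

\end{document}
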